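# The Efros–Shklovskii bound for the strongly disordered Coulomb glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many properties of disordered insulators are attributed to the Coulomb gap, a depletion of single-particle states near the Fermi level. Efros and Shklovskii predicted in 1975 that the density of sites with energy within $\varepsilon$ of this level is at most of order $\varepsilon^d$ in dimension $d$. However, their stability argument separates only occupied sites from empty ones, and it does not exclude large clusters of low-energy sites of one kind. We prove the bound, in the form $\varepsilon^{d-o(1)}$, for the ground state of the standard lattice model with independent uniform site energies. The result holds in dimensions two and three at every sufficiently large fixed disorder strength. The proof treats the sites frozen by the disorder as random discrete charges, and shows that the field acting on the other sites contains continuous random charges at all large scales. An isolating lemma then limits the number of well-separated low-energy sites.

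## 1. Introduction

Electrons in doped semiconductors and other disordered insulators are localized, and their Coulomb interaction is poorly screened. The resulting Coulomb gap has been observed by tunneling [12], and it is the usual explanation for the temperature dependence of the hopping conductivity (see [21] for a survey). Most theoretical and numerical work uses the lattice model of Efros [7], in the form recalled in [9]. Each site of a finite set $\Lambda\subset\mathbb Z^d$, $d\in\{2,3\}$, carries a charge $s_x=\pm\frac12$ according to whether it is occupied or empty. The energy is

$$
H(s)=\sum_x\phi_xs_x+\frac12\sum_{x\ne y}\frac{s_xs_y}{|x-y|}, \tag{1}
$$

where the $\phi_x$ are independent and uniform on $[-W,W]$, with $W\gg1$. The ground state is almost surely unique, and its *single-particle energies* are

$$
u_x=\phi_x+v_x,\qquad v_x=\sum_{y\neq x}\frac{s_y}{|x-y|}.
$$

Reversing $s_x$ costs $-2s_xu_x=|u_x|$. Given $\varepsilon>0$, we call $x$ *soft* if $|u_x|\le\varepsilon$. When $\Lambda$ is a cube of side $L$, the expected fraction of soft sites is the integrated density of states $N_L(\varepsilon)$.

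One approach to bounding $N_L$ is the argument of Efros and Shklovskii [8]. Moving an electron from $x$ to $y$ costs $|u_x|+|u_y|-|x-y|^{-1}$, so a soft occupied site and a soft empty site are at distance at least $1/(2\varepsilon)$. If all soft sites were so separated, their density would be $O(\varepsilon^d)$. The argument says nothing, though, about two soft sites of the same kind, and soft sites do cluster in simulations [6, 17]. Stability alone cannot close this gap: for a suitable deterministic potential, the empty lattice is the ground state and every site is soft.

The prediction has since been studied through self-consistent equations [7, 9], mean-field theory [16, 17] and simulation [3, 10, 14]. The exponent is expected to be exact in two dimensions, while a further depletion at very small energies is predicted in three [4, 7]. Conditioning on all site energies but one gives $N_L(\varepsilon)\le\varepsilon/W$, which is the bound for noninteracting electrons. We know of no published proof of a larger exponent for the model (1).

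In this article, we prove that there is a $W_0$ such that, for all $W\ge W_0$ and $\delta>0$,

$$
\limsup_{L\to\infty}N_L(\varepsilon)\le C_{W,\delta}\,\varepsilon^{d-\delta}. \tag{2}
$$

In particular, if the limiting density of states behaves like $|\varepsilon|^\alpha$, then $\alpha\ge d-1$.

The main difficulty is that the disorder is weak at long wavelengths, since its average over a region of size $\ell$ has order $\ell^{-d/2}$. We obtain the missing randomness from sites whose charge is fixed by the sign of $\phi_x$. These charges are discrete, but together with the site energies they generate continuous random charges of size $\ell^{d/2-o(1)}$ at scale $\ell$. Several soft sites far from one another then require several independent coincidences.

The tools have precedents in other settings. Splitting a convenient independent summand from a random variable is the idea behind Bernoulli decompositions [1]. Smoothing a lattice variable by uniform noise is known as dithering [20], and it has a Gaussian counterpart in [13]. Chulaevsky [5] showed that long-range potentials of discrete charges can have smooth marginal laws; here we need a statement about the joint law of the entire field. Our last step is a variant of the isolating lemma [18], whose multiobjective relatives appear in smoothed analysis [15].

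In Section 2 we identify the frozen sites and define the field acting on the others. Section 3 constructs the continuous charges, and Section 4 uses them to prove (2). Section 5 discusses the limits of the result. Throughout, $B(x,r)$ is the set of lattice points within Euclidean distance $r$ of $x$. We put $K(x)=1/|x|$ and $K(0)=0$, and write $Kg(x)=\sum_yK(x-y)g_y$. In Sections 2 and 3, the constants $c,C$ do not depend on $W$ or $\Lambda$.

## 2. Frozen sites

We first separate each site energy into a coarse part and a noise that can be divided among infinitely many uses. Let

$$
Z=\sum_{n\ge1}\frac{U_n}{n(n+1)},
$$

where the $U_n$ are independent and uniform on $[-1,1]$. Then $|Z|\le1$.

**Proposition 1.** *A uniform variable on $[-1,1]$ can be written as $\eta+aZ$, where $(\eta,a)$ is independent of $Z$ and has the same law as $(-\eta,a)$, with $0<a\le1/100$ and $\mathrm E\,a^{-1/2}<\infty$.*

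*Proof of Proposition 1.* Consider a uniform point of an interval, say $[0,\lambda]$. Put $a=\lambda/200$ and draw an independent copy of $Z$. The interval $[a,\lambda-a]+aZ$ contains the point with probability $0.99$, whatever the value of $Z$. On this event the point equals $\eta+aZ$, with $\eta$ uniform on $[a,\lambda-a]$ and independent of $Z$.

Otherwise the point is uniform on one of two end intervals of length at most $\lambda/100$, and we repeat the procedure there with a fresh copy of $Z$. The expectation of the new length to the power $-1/2$, restricted to this event, is at most $\lambda^{-1/2}/5$. Summing a geometric series gives $\mathrm E\,a^{-1/2}<\infty$. The procedure is symmetric under reflection. $\square$

We may therefore write $\phi_x=W(\eta_x+a_xZ_x)$, independently for all $x\in\mathbb Z^d$. We refer to the pairs $(|\eta_x|,a_x)$ as the *labels*. Given the labels, the signs of the $\eta_x$ are independent and fair. A site is *deep* if $|\eta_x|\ge0.9$ and *shallow* if $|\eta_x|\le0.7$. These events have probabilities at least $0.09$ and $0.69$, respectively.

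Let $r_0=W^{1/4}$, and put $\kappa(x)=(|x|^{-1}-r_0^{-1})_+$ with $\kappa(0)=0$. Let $w_y=-\frac12$ at shallow sites and $w_y=\frac12$ elsewhere. We call $x$ *irregular* if

$$
\sum_y\kappa(y-x)w_y>-0.1\sum_y\kappa(y).
$$

The left side has mean at most $-0.19\sum\kappa$. Moreover $\sum\kappa\ge cr_0^{d-1}$ and $\sum\kappa^2\le Cr_0$. By Hoeffding's inequality [11], a site is irregular with probability at most $e^{-cr_0}$.

**Proposition 2.** *Let $W$ be sufficiently large. Then $|v_x|\le4W$ for all $x\in\Lambda$. If $B(x,W^4)$ is contained in $\Lambda$ and has no irregular site, then $|v_x|\le0.8W$.*

*Proof of Proposition 2.* Regard $\mathbb Z^d$ as a subset of $\mathbb R^3$, and spread each charge over a sphere of small fixed radius $b$. The resulting potential is

$$
V(z)=\sum_{y\in\Lambda}\frac{s_y}{\max(|z-y|,b)}.
$$

Let $M=\sup|V|$. With the term $y=x$ removed, this function is harmonic and bounded by $M+1$ in the ball of radius $1/2$ about $x$, and it equals $v_x$ at the center. If $b$ is small enough, the gradient estimate for harmonic functions shows that it stays within $(M+1)/2$ of $v_x$ on the sphere of radius $b$.

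The function $V$ vanishes at infinity and is subharmonic away from the spheres with $s_x=\frac12$. At such sites $u_x\le0$, so $v_x\le W$. The maximum principle, applied to $V$ and likewise to $-V$, gives

$$
M\le W+\frac1{2b}+\frac{M+1}2 .
$$

Hence $M\le3W$, and the first assertion follows.

Next, the charges within distance $W^{1/3}$ of a point $z$ contribute at most $CW^{2/3}$ to $|V|$. The potential of the others is bounded by $4W$ and is harmonic within distance $W^{1/3}-1$ of $z$. Therefore

$$
|V(z)-V(z')|\le CW^{11/12}\qquad\text{if }|z-z'|\le2r_0. \tag{3}
$$

Suppose that $V(z)\ge0.79W$ and $|z-x'|\le1$, where $x'$ is not irregular and $B(x',r_0+2)\subset\Lambda$. By (3), every shallow $y\in B(x',r_0)$ has $v_y>0.71W\ge|\phi_y|$, and so is empty. Thus $s_y\le w_y$ throughout this ball.

By Newton's theorem, the potential at $z$ of a unit charge spread about $y$ exceeds its mean over the sphere of radius $r_0$ about $z$ by

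$$
\kappa(y-x')+O\big((1+|y-x'|)^{-2}\big).
$$

The difference vanishes when $|y-x'|>r_0+2$. The mean of $V$ over that sphere is therefore at least

$$
V(z)+cr_0^{d-1}-Cr_0^{d-2}\log r_0\ge V(z)+2 .
$$

Choose $z'$ on the sphere with $V(z')\ge V(z)+2$. If $d=3$, or if $d=2$ and $|z'_3|\le\frac12$, then $z'$ is within distance $1$ of the lattice. Otherwise, apply the Poisson formula in the half-space $\{\pm z_3>\frac12\}$ that contains $z'$. Boundary points farther than $W^2$ from $z'$ have total weight $O(r_0/W^2)$. Since $M\le3W$, some nearer boundary point has potential at least $V(z')-1$.

In every case we have found a point within $2W^2$ of $z$, and within $1$ of the lattice, where the potential is at least $V(z)+1$. If $v_x>0.8W$, we can take $\lceil3W\rceil$ such steps from $x$ while staying within distance $W^4/2$ of $x$. This contradicts $M\le3W$. The lower bound on $v_x$ is symmetric. $\square$

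If $x$ is deep and satisfies the hypothesis of Proposition 2, then $s_x=-\frac12\operatorname{sign}\eta_x$ and $|u_x|\ge0.09W$. Such a site acts as a fixed random charge.

The construction in the next section must avoid irregular sites and sites with very little noise.

**Definition 1** (Defects). An irregular site carries a *defect* of radius $2W^4$. A site with $r_x:=(W^{1/2}a_x)^{-1/60}\ge1$ carries a defect of radius $r_x$. A defect *covers* the points within its radius.

Each defect is determined by the labels within its radius. By Proposition 1 and Markov's inequality,

$$
\Pr(x\text{ carries a defect of radius}\ge t)\le CW^{-1/4}t^{-30},\qquad t\ge1. \tag{4}
$$

Now fix two lengths $\ell,\rho$ such that

$$
\ell^{1/2}\ge2W^4,\qquad \ell\log\ell\le\rho\le\ell^4,\qquad B(0,3\rho)\subset\Lambda. \tag{5}
$$

The labels divide $\Lambda$ into three sets:

1. The *frozen* set $F$ consists of the deep sites of $B(0,2\rho)$ that have no irregular site within distance $W^4$.
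2. The *exceptional* set $E$ consists of the $x\in\Lambda\setminus F$ with $r_x>\ell^{1/2}$ and $r_x\ge|x|-2\rho$.
3. The *active* set is $\Lambda'=\Lambda\setminus(F\cup E)$.

The conditions on $r_x$ that define $E$ are independent across sites. By (4), their probabilities sum to at most $C\rho^d\ell^{-15}\le C\ell^{-3}$. Hence

$$
\Pr(|E|\ge m)\le(C\ell^{-3})^m. \tag{6}
$$

We call a defect *small* if its radius is at most $\ell^{1/2}$. If $z\in B(0,2\rho)$ is not covered by a small defect, then no irregular site lies within $2W^4$ of $z$. Also $r_x\le1+|x-z|$ for every active $x$, that is,

$$
a_x\ge W^{-1/2}(1+|x-z|)^{-60},\qquad x\in\Lambda'. \tag{7}
$$

Finally, define the *effective field* on the active sites by

$$
\Psi_x=\phi_x-\frac12\sum_{y\in F}K(x-y)\operatorname{sign}\eta_y,\qquad x\in\Lambda'.
$$

If $s_E$ is the restriction of the ground state to $E$, then its restriction to $\Lambda'$ minimizes

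$$
\sum_{x\in\Lambda'}\big(\Psi_x+Ks_E(x)\big)s_x+\frac12\sum_{x,y\in\Lambda'}K(x-y)s_xs_y. \tag{8}
$$

## 3. Continuous charges in the effective field

Our aim in this section is to represent $\Psi$, in law, as the potential of independent continuous charges plus an independent remainder. The noise $Z_x$ can absorb directly only charges whose potential decays quickly, so we begin with these.

### 3.1. Null patterns

Fix $k=70$. Let $\mathcal P$ be the space of polynomials on $\mathbb R^d$ of degree at most $k$ in each variable.

**Definition 2** (Null patterns). A *pattern* is a finitely supported real function on $\mathbb Z^d$. We write $g\equiv g'$ if $\sum_xg_xP(x)=\sum_xg'_xP(x)$ for all $P\in\mathcal P$. The pattern $g$ is *null* if $g\equiv0$.

Let $Q=\{0,\dots,k+1\}^d$. Fix a basis $\omega^1,\dots,\omega^D$ of the null patterns supported on $Q$, with integer entries and with

$$
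\omega^1=\sum_{n=0}^{k+1}(-1)^n\binom{k+1}n\delta_{ne_1}.
$$

We also put $\omega^0=\delta_0$.

**Proposition 3.** *The following hold.*

1. *If $g$ is null and supported in $B(z,r)$, then $|Kg(x)|\le C\|g\|_1r^{71}|x-z|^{-72}$ for $|x-z|\ge2r$.*
2. *Let $\mathcal C\subset\mathbb Z^d$ be finite and nearest-neighbor connected, and let $S=\mathcal C+Q$. The patterns $\omega^i(\cdot-y)$, with $y\in\mathcal C$ and $i\ge1$, span the null patterns on $S$. For every $z\in\mathbb Z^d$, some integer pattern on $S$ is equivalent to $\delta_z$.*
3. *Let $\lambda$ be large. A lattice cube of side $\lambda/4$ in $z+[0,\lambda]^d$ supports a pattern $b\equiv\delta_z$ with $\|b\|_\infty\le C\lambda^{-d}$.*
4. *There are patterns $\tau_0,\tau_1,\ldots\equiv\delta_0$ with entries $\pm1$ on their supports. These supports are disjoint, have equal cardinality, and lie in the positive orthant.*

*Proof of Proposition 3.* The first statement is Taylor's formula for $K$.

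For the second, a function on $S$ that annihilates the stated patterns agrees with an element of $\mathcal P$ on each $y+Q$. Adjacent translates of $Q$ share a grid of $(k+1)^d$ points, so these polynomials coincide. The function thus annihilates all null patterns on $S$. Lagrange interpolation on such a grid gives the required integer pattern, because the Lagrange polynomials of consecutive integers take integer values on $\mathbb Z$.

For the third, work first in one dimension and put $h=\lfloor\lambda/(4k+4)\rfloor$. Lagrange extrapolation to $z$ from $k+1$ points of spacing $h$ has bounded weights. Average over $h$ disjoint progressions, and then take the tensor product.

For the fourth, we use Prouhet's construction [2]. Write $\prod_{i=0}^k(1-t^{2^i})=1-\sum_{x\ge1}\tau(x)t^x$. The nonzero coefficients are $\pm1$, and the zero of order $k+1$ at $t=1$ gives $\tau\equiv\delta_0$. Let $\tau_n$ be $\tau^{\otimes d}$ dilated by $2^{(k+1)n}$. $\square$

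### 3.2. Smoothing integer charges

**Definition 3** (Flatness). Let $G$ be $\mathbb Z$ or $\mathbb R$. A random vector $X$ is *$(\theta,R)$-flat along $f$ over $G$* if there is a measure of mass $\theta$ whose translates by $tf$, for $t\in G\cap[-R,R]$, are all dominated by the law of $X$.

Averaging these translates shows that, for any prescribed law of a variable $T$ on $G\cap[-R,R]$,

$$
X\overset{\rm law}=X'+\iota\,Tf. \tag{9}
$$

Here $\iota\in\{0,1\}$ is a coin with success probability $\theta$, and $T$ is independent of $(X',\iota)$.

The next result shows that continuous null patterns of unit size suffice to smooth integer charges of much larger size. Let $\chi(u)=\cos^2(\pi u/2)\mathbf 1_{|u|\le1}$. For a positive integer $B$, the function $q_B(n)=B^{-1}\chi(n/B)$ is a probability mass function on $\mathbb Z$.

**Proposition 4.** *Let $\mathcal C$ and $S$ be as in Proposition 3. Let*

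$$
X=\sum_{y\in S}N_y\delta_y+\sum_{y\in\mathcal C}\sum_{i=1}^DU_{y,i}\,\omega^i(\cdot-y),
$$

*where the $N_y$ have law $q_B$, the $U_{y,i}$ are uniform on $[0,1]$, and all are independent. Let $f\in\mathbb R^S$, and suppose that $B\ge C|S|$ and $8\pi R\|f\|_2\le B$. Then $X$ is $(\frac12,R)$-flat along $f$, over $\mathbb R$ if $f$ is null and over $\mathbb Z$ if $f\equiv\delta_z$ for some $z\in\mathbb Z^d$.*

*Proof of Proposition 4.* Let $\mathcal N$ be the space of null patterns on $S$. Normalize Lebesgue measure on $\mathcal N$ so that $\mathcal N\cap\mathbb Z^S$ has covolume one, and extend it by translation to the group $\mathcal G=\mathbb Z^S+\mathcal N$. By Proposition 3, every admissible shift $tf$ belongs to $\mathcal G$.

The second sum in $X$ has sup norm at most a constant $C_1$, and it has a density $w$ on $\mathcal N$. One of its independent summands is uniform on a fundamental domain of a full-rank sublattice of $\mathcal N\cap\mathbb Z^S$. The sum is therefore uniform modulo $\mathcal N\cap\mathbb Z^S$. Setting $w=0$ off $\mathcal N$, we obtain

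$$
\sum_{n\in\mathbb Z^S}w(x-n)=1\quad\text{for almost every }x\in\mathcal G. \tag{10}
$$

Put $q(x)=\prod_{y\in S}B^{-1}\chi(x_y/B)$ for $x\in\mathbb R^S$. By (10), the density $\sum_nq(n)w(x-n)$ of $X$ is at least $\inf_{\|e\|_\infty\le C_1}q(x+e)$. It therefore dominates every admissible translate of

$$
p(x)=\inf\{q(x+tf+e):\ t\in[-R,R],\ \|e\|_\infty\le C_1\}.
$$

To estimate the mass of $p$, put $\zeta=(2C_1+1)/B$ and $P(u)=\prod_y\chi(|u_y|+\zeta)$. Using (10) again, and then comparing each integer point with its unit cube, gives

$$
\int_{\mathcal G}p\ \ge\ \sum_{n\in\mathbb Z^S}\ \inf_{|t|\le R,\ \|e\|_\infty\le2C_1}q(n+tf+e)\ \ge\ \int_{\mathbb R^S}\inf_{|t|\le R}P(u+tf/B)\,du .
$$

The last integral is at least $\int P-(2R/B)\int|\partial_fP|$, and $1-2\zeta|S|\le\int P\le1$. In $\int(\partial_fP)^2/P$ the mixed terms vanish, and $\int\chi'^2/\chi=\pi^2$. The Cauchy–Schwarz inequality thus gives $\int|\partial_fP|\le\pi\|f\|_2$. Under the hypotheses, the mass of $p$ is at least $\frac12$. $\square$

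### 3.3. Iteration over scales

We use integer scales satisfying $\ell_{j+1}=2^j\ell_j$ for $j\ge j_0$. The constants $j_0$ and $\ell_{j_0}$ are chosen in the next proof and do not depend on $W$. Note that $\log_2\ell_j=j^2/2+O(j)$.

**Proposition 5.** *There is a $W_0$ with the following property. Let $W\ge W_0$, and let $\ell=\ell_J$ and $\rho$ satisfy (5). Then, jointly with the labels,*

$$
\Psi\overset{\rm law}=\Xi+\sum_{y\in\Gamma,\ |\ell y|\le\rho}\ \sum_{i=0}^DT_{y,i}\,Kg_{y,i},\qquad g_{y,i}=\sum_{z\in Q}\omega^i_z\,\beta_{y+z}, \tag{11}
$$

*for a random vector $\Xi$, a random set $\Gamma\subset\mathbb Z^d$ and random patterns $\beta_y$, $y\in\Gamma+Q$. As $J\to\infty$, the following hold with deterministic and uniform error terms.*

1. *The $T_{y,i}$ are independent of one another and of the labels, $\Xi$, $\Gamma$ and $\beta$. For each $i$ they may be given any prescribed law on $[-R,R]$, integer-valued if $i=0$, where $R=\ell^{d/2-o(1)}$.*
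2. *Each $\beta_y$ is equivalent to $\delta_{\ell y}$, is supported in $\ell y+[-2\ell,2\ell]^d$, and satisfies $\|\beta_y\|_\infty\le\ell^{-d+o(1)}$.*
3. *For every $A$, $\Pr(y\notin\Gamma)=O(\ell^{-A})$.*

*Proof of Proposition 5.* Keeping $\Psi$ fixed, we construct a representation of this form at every level $j_0\le j\le J$, with a set $\Gamma_j$ of *good* vertices and a range $R_j$. A vertex $y$ of level $j$ has position $\ell_jy$. The representation at level $j$ includes only the vertices needed for (11), whose positions lie in $B(0,\rho+C\ell)$. We define goodness on all of $\mathbb Z^d$ by tossing extra independent coins wherever (9) is not applied.

**The first level.** Suppose that $j_0$ and $R_{j_0}$ are given. Put $p=2^{-6dj_0}$ and $\theta=1-p/(3D+3)$. Choose $n_1$ so large that a binomial variable with parameters $(n_1,\frac12)$ is $(\sqrt\theta,R_{j_0})$-flat along $1$ over $\mathbb Z$. This is possible because the total variation distance between the binomial law and its unit shift tends to zero.

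Call $\tau_n$ *live* at $z$ if all sites in the support of $\tau_n(\cdot-z)$ are deep and the signs of $\eta$ on this support form one of the two patterns $\pm\tau_n(\cdot-z)$. These events are independent in $n$ and have the same positive probability. Choose $n_2$ so that at least $n_1$ of the first $n_2$ patterns are live with probability at least $1-p/3$. Then choose $\ell_{j_0}$ so that their supports lie in $(0,\ell_{j_0})^d$.

A vertex $y$ with position $z$ is good if three conditions hold:

1. At least $n_1$ of these patterns are live at $z$.
2. No small defect covers $z$.
3. Each of $D+1$ coins with success probability $\theta$ succeeds.

We set $\beta_y=\delta_z$.

At each needed vertex satisfying the first two conditions, select the first $n_1$ live patterns. Their sites belong to $F$. Condition on the labels and on all signs, except for one overall sign for each selected pattern. Up to a constant vector, these patterns contribute $\sum_n\xi_nK\tau_n(\cdot-z)$ to $\Psi$, where the $\xi_n$ are independent fair bits.

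At each active site $x$, list the pairs $(y,i)$ in order of increasing $|x-\ell_{j_0}y|$. Assign the $n$th term of the series for $Wa_xZ_x$ to the $n$th pair. The pair $(y,i)$ then has its own noise vector $\nu_{y,i}$, with independent uniform coordinates. By (7), their half-widths satisfy

$$
b_x\ge cWa_x(1+|x-z|)^{-2d}\ge cW^{1/2}(1+|x-z|)^{-66}.
$$

By Proposition 3, a function $h_x=C(1+|x-z|)^{-72}$ bounds the absolute values of all the vectors

$$
\sum_n\xi_nK(\tau_n-\delta_0)(\cdot-z)\qquad\text{and}\qquad tK\omega^i(\cdot-z),\quad i\ge1,\ |t|\le R_{j_0}.
$$

Let $\mu$ be the restriction of the law of $\nu_{y,i}$ to $\prod_x[-b_x+h_x,b_x-h_x]$. For large $W$, its mass is at least

$$
1-\sum_xh_x/b_x\ge1-CW^{-1/2}\ge\sqrt\theta .
$$

Every translate of $\mu$ by a vector bounded by $h$ is dominated by the law of $\nu_{y,i}$. For $i\ge1$, the vector $\nu_{y,i}$ is therefore $(\theta,R_{j_0})$-flat along $K\omega^i(\cdot-z)$ over $\mathbb R$.

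For $i=0$, the same fact shows that the law of $\nu_{y,0}+\sum_n\xi_nK\tau_n(\cdot-z)$ dominates the convolution of $\mu$ with the law of $(\sum_n\xi_n)K\delta_z$. This vector is therefore $(\theta,R_{j_0})$-flat along $K\delta_z$ over $\mathbb Z$.

All these summands of $\Psi$ are conditionally independent. Applying (9) to each of them, and collecting the unused terms in $\Xi$, gives the representation at level $j_0$.

**From one level to the next.** Put $\lambda=2^j$ and $n_0=4k+16$. In this step, distances between vertices are measured in the sup norm. For a vertex $Y$ of level $j+1$, let

$$
\Delta_Y=\lambda Y+\{-\lambda,\dots,(k+3)\lambda\}^d .
$$

Call $Y$ *clean* if $\Delta_Y\setminus\Gamma_j$ has diameter at most $n_0$.

Consider the cube $\lambda Y+\{0,\dots,\lambda/4\}^d$ and its translate by $(\lambda/2)e_1$. Choose the first of these that has no bad vertex within distance $n_0+k+2$, if either qualifies. On it, take the pattern $b_Y\equiv\delta_{\lambda Y}$ of Proposition 3, and set

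$$
\beta^{(j+1)}_Y=\sum_yb_{Y,y}\,\beta^{(j)}_y .
$$

The equivalence and support conditions pass to the new patterns. Since the old supports have bounded overlap, the bound on the sup norm is multiplied by at most $C\lambda^{-d}$.

Suppose that $Y$ is clean. If $j_0$ is large, a cube has been chosen for every vertex of $Y+Q$. Enclose the bad vertices of $\Delta_Y$, if there are any, in a cube of side $n_0$. Let $\mathcal C$ be the set of $y$ such that $y+Q$ lies in $\Delta_Y$ and misses this cube. It is a large box with at most one box of bounded size removed, so it is connected because $d\ge2$. The set $S=\mathcal C+Q$ consists of good vertices and supports the patterns

$$
f^i=\sum_{z\in Q}\omega^i_z\,b_{Y+z},\qquad0\le i\le D.
$$

Here $f^0\equiv\delta_{\lambda Y}$, the other $f^i$ are null, $\|f^i\|_2\le C\lambda^{-d/2}$ and $|S|\le C\lambda^d$.

We make $j^3$ independent attempts to extract each $f^i$. Put $M=(k+5)^d(D+1)j^3$ and $B=\lfloor R_j/M\rfloor$. At level $j$, prescribe $T_{y,0}$ to be a sum of $M$ independent variables of law $q_B$. For $i\ge1$, prescribe $T_{y,i}$ to be a sum of $M$ independent uniform variables on $[0,1]$. Each $y$ belongs to at most $(k+5)^d$ of the sets $\Delta_Y$. Every attempt can therefore be given its own independent copy of the vector $X$ of Proposition 4, which contributes $K(\sum_yX_y\beta^{(j)}_y)$ to $\Psi$.

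For suitable constants $C_2,c_2$ depending only on $d$, Proposition 4 applies with range $R_{j+1}$ when

$$
R_j\ge C_2\,j^32^{dj},\qquad R_{j+1}=c_2\,j^{-3}2^{dj/2}R_j. \tag{12}
$$

Take $R_{j_0}=C_2j_0^32^{dj_0}$. For large $j_0$, the inequality in (12) then holds at all levels.

Apply (9) to every attempt. Declare $Y$ good if it is clean and, for each $i$, at least one attempt succeeds. For good $Y$, keep the variable from the first successful attempt for each $i$. Put all other terms into $\Xi$. This gives the representation at level $j+1$.

The factors lost in (12) and in the sup norms have product $2^{O(J\log J)}=\ell^{o(1)}$. This proves the first two assertions.

**The probability of failure.** Let $p_j$ be the probability that a vertex of level $j$ is bad when we count only the small defects of radius at most $\ell_j$. Under this convention, its status depends on labels, signs and coins within sup distance $(2k+8)\ell_j$ of its position. Vertices more than $n_0$ apart thus have independent statuses. For $j=J$ the convention changes nothing.

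A bad vertex of level $j+1$ requires two such bad vertices of level $j$, or $j^3$ failed attempts, or a nearby small defect with radius in $(\ell_j,\ell_{j+1}]$. By (4),

$$
p_{j+1}\le C2^{2dj}p_j^2+C2^{-j^3}+CW^{-1/4}\ell_{j+1}^d\ell_j^{-30}\,\mathbf 1_{\ell_j<\ell^{1/2}} . \tag{13}
$$

Also $p_{j_0}\le2p/3+C\ell_{j_0}^dW^{-1/4}$.

We choose $j_0$ large, then $R_{j_0},n_1,n_2,\ell_{j_0}$ as above, and finally $W_0$. Since $2^{6dj}\ell_{j+1}^d\ell_j^{-30}$ is bounded in $j$, these choices can be made so that (13) gives $p_j\le2^{-6dj}$ by induction. The first term of (13) is then at most $p_j^{3/2}$.

For large $J$ and $j\ge3J/4$, the last term vanishes, so

$$
p_{j+1}\le\max\big(p_j^{5/4},\,2^{-J^3/4}\big).
$$

Iterating over these levels gives $p_J\le2^{-J^3/4}$ for large $J$. This is smaller than any fixed power of $1/\ell$. $\square$

## 4. The density of states

### 4.1. An isolating lemma

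The ground state energy is a concave function of the continuous charges. The next proof uses the monotonicity of its supergradients [19], in an approximate form that also applies to nearly optimal states.

**Proposition 6.** *Let $h_s(t)=a_s+p_s\cdot t$ be finitely many affine functions on $\mathbb R^m$, and let $\Phi=\min_sh_s$. Let $0<r\le P$. Define $\mathcal E$ to be the set of $t$ for which the convex hull of*

$$
\{p_s:\ |p_s|\le P,\ h_s(t)\le\Phi(t)+\varepsilon\}
$$

*contains a ball of radius $r$. Then the volume of $\mathcal E$ is at most $C_m(\varepsilon P/r^2)^m$.*

*Proof of Proposition 6.* Take an $r/2$-net of the ball of radius $P$ with at most $C_m(P/r)^m$ points. To each $t\in\mathcal E$, assign a net point $q$ such that the hull contains the ball of radius $r/2$ about $q$.

For every $p$ in the hull and every $t'$, we have $\Phi(t')\le\Phi(t)+\varepsilon+p\cdot(t'-t)$. Minimizing over that ball gives

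$$
\Phi(t')\le\Phi(t)+\varepsilon+q\cdot(t'-t)-\tfrac r2|t'-t|.
$$

If $t'$ is assigned the same $q$, we may add the inequality with $t$ and $t'$ exchanged. This yields $|t'-t|\le2\varepsilon/r$. So $\mathcal E$ is covered by $C_m(P/r)^m$ sets of at most this diameter. $\square$

### 4.2. Counting soft sites

From now on $W\ge W_0$ is fixed, and constants may depend on it. The terms $o(1)$ are deterministic and tend to zero with $\varepsilon$, uniformly in $\Lambda$ and in the scale $\sigma$ below.

**Proposition 7.** *For all $\gamma\in(0,1/10)$ and $A>0$ there is an integer $m$ such that the following holds for small $\varepsilon$. Suppose that*

$$
\varepsilon^{-\gamma}\le\sigma\le\varepsilon^{-1+(2d+1)\gamma},\qquad B(0,6\sigma\varepsilon^{-2\gamma})\subset\Lambda .
$$

*Then, with probability at least $1-\varepsilon^A$, the ball $B(0,\sigma\varepsilon^{-2\gamma})$ does not contain $2m$ soft sites at mutual distances at least $\sigma\varepsilon^{-\gamma}$.*

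*Proof of Proposition 7.* Fix $m>(A+1)/\gamma$. Let $\ell$ be the largest scale $\ell_J\le\sigma$, and put $\rho=2\sigma\varepsilon^{-2\gamma}$. Then $\ell=\sigma\varepsilon^{o(1)}$ and $\rho\le2\sigma^3$, so (5) holds for small $\varepsilon$. By (6), we have $|E|<m$ except with probability $o(\varepsilon^A)$.

**Reduction to the effective field.** Let $C_3\ell$ bound the diameters of the supports of the $g_{y,1}$. For $z,z'\in B(0,2\rho)$ with $|z-z'|\le C_3\ell$,

$$
\sum_x\big(K(x-z)-K(x-z')\big)^2\le C\ell^{d-2}\log\ell .
$$

Given the labels, the frozen charges are independent and symmetric. By Hoeffding's inequality, their potential differs by at most $\ell^{d/2-1}\log^2(1/\varepsilon)$ across every such pair, except with probability $o(\varepsilon^A)$. The total potential is bounded by $4W$, by Proposition 2, and the potential of $E$ is bounded by $m$. The active part $s$ of the ground state then satisfies

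$$
|Ks(z)-Ks(z')|\le2\ell^{d/2-1}\log^2(1/\varepsilon)\quad\text{for all such }z,z'. \tag{14}
$$

Frozen sites are not soft. It therefore suffices to bound the probability of the following event $\mathcal B$. We have $|E|<m$, and for some $s_E\in\{\pm\frac12\}^E$ there are a minimizer $s$ of (8) and active sites $x_1,\dots,x_m\in B(0,\rho/2)$ such that:

1. The state $s$ satisfies (14).
2. The sites have mutual distances at least $\ell\varepsilon^{-\gamma}$.
3. Reversing the charge at any one of them costs at most $\varepsilon$.

This event depends only on the labels and $\Psi$, so we may compute its probability from (11). Take the $T_{y,1}$ uniform on $[-R,R]$ and the other variables equal to zero. Except with probability $o(\varepsilon^A)$, all $y$ with $|\ell y|\le\rho$ are good. Condition on labels, $\Xi$, $\Gamma$ and $\beta$ for which this holds, and write $f_y=Kg_{y,1}$.

**The potentials $f_y$.** Near the support of $g_{y,1}$ we use the bound on $\|\beta_y\|_\infty$, and away from it we use Proposition 3. Together they give

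$$
|f_y(x)|\le\varepsilon^{-o(1)}\ell^{-1}\big(1+|x-\ell y|/\ell\big)^{-3}. \tag{15}
$$

We also claim that each $x\in B(0,\rho/2)$ has a vertex $y(x)$ with

$$
|x-\ell y(x)|\le\varepsilon^{-o(1)}\ell,\qquad|f_{y(x)}(x)|\ge\varepsilon^{o(1)}\ell^{-1}. \tag{16}
$$

To see this, choose $y_0$ with $|x-\ell y_0|\le\ell$. Let $\bar\beta=\varepsilon^{-o(1)}$ be a deterministic bound on the norms $\|\beta_y\|_1$, and let $h=\lceil C\bar\beta\rceil$ with $C$ large. Each $\beta_y$ has total charge one, so for $0\le n\le k+1$,

$$
K\beta_{y_0+(n+1)he_1}(x)=\frac1{(n+1)h\ell}+O\Big(\frac{\bar\beta}{h^2\ell}\Big).
$$

Since $\sum_n(-1)^n\binom{k+1}n/(n+1)=1/(k+2)$, it follows that

$$
\sum_{n=0}^{k+1}(-1)^n\binom{k+1}nK\beta_{y_0+(n+1)he_1}(x)\ge\frac c{h\ell}.
$$

The identity $(1-t^h)^{k+1}=(1+t+\dots+t^{h-1})^{k+1}(1-t)^{k+1}$ expresses the left side as a sum of $h^{k+1}$ terms $f_y(x)$ with $|y-y_0|\le Ch$. One of these terms satisfies (16).

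Finally, $g_{y,1}$ has total charge zero and $\|g_{y,1}\|_1\le\varepsilon^{-o(1)}$. Thus (14) implies

$$
\Big|\sum_{x\in\Lambda'}s_xf_y(x)\Big|=\Big|\sum_zg_{y,1}(z)\,Ks(z)\Big|\le\varepsilon^{-o(1)}\ell^{d/2-1}. \tag{17}
$$

**Isolation.** Fix $s_E$ and distinct vertices $y_1,\dots,y_m$. Condition on all the variables $T_{y,1}$ except $t=(T_{y_1,1},\dots,T_{y_m,1})$. The energy (8) of each state $s$ is then affine in $t$, with slope

$$
p_s=\Big(\sum_{x\in\Lambda'}s_xf_{y_a}(x)\Big)_{1\le a\le m}.
$$

Suppose that $\mathcal B$ occurs with $y(x_a)=y_a$. By (16), the vertices $y(x_a)$ are indeed distinct. Reversing the charge at $x_b$ changes $p_s$ by plus or minus the $b$th column of the matrix $(f_{y_a}(x_b))$. In absolute value, the diagonal entries are at least $\varepsilon^{o(1)}/\ell$ by (16), and the other entries are at most $\varepsilon^{3\gamma-o(1)}/\ell$ by (15). The least singular value is therefore at least $\varepsilon^{o(1)}/\ell$.

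It follows that the slopes of the minimizer and of its $m$ reversals span a simplex containing a ball of radius $r=\varepsilon^{o(1)}/\ell$. By (15) and (17), these slopes have norm at most $P=\varepsilon^{-o(1)}\ell^{d/2-1}$. Thus $t$ lies in the set $\mathcal E$ of Proposition 6. This has probability at most

$$
C_m\Big(\frac{\varepsilon P}{r^2R}\Big)^m=\big(\ell\,\varepsilon^{1-o(1)}\big)^m .
$$

There are at most $2^m$ choices of $s_E$ and $(C\rho/\ell)^{dm}$ choices of vertices. The conditional probability of $\mathcal B$ is therefore at most

$$
\big(\sigma\varepsilon^{1-2d\gamma-o(1)}\big)^m\le\varepsilon^{\gamma m-o(1)}=o(\varepsilon^A).\qquad\square
$$

Applying this proposition at finitely many scales gives the main result.

**Theorem 1.** *Let $d\in\{2,3\}$, $W\ge W_0$, $\delta\in(0,1)$ and $A>0$. There is a constant $C=C(W,\delta,A)$ such that the following hold for all $\varepsilon\in(0,1)$.*

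1. *If $B(0,1/\varepsilon)\subset\Lambda$, then with probability at least $1-C\varepsilon^A$ the ball $B(0,\varepsilon^{-1+\delta})$ contains at most $C\varepsilon^{-\delta}$ soft sites.*
2. *For every $L$,*
$$
N_L(\varepsilon)\le C\big(\varepsilon^{d-\delta}+L^{-1}\big).
$$

*Proof of Theorem 1.* We may assume that $\varepsilon$ is small. Take $\gamma=1/n$ for an integer $n>10$ with $2d\gamma\le\delta$. Put $\rho_i=\varepsilon^{-i\gamma}$ and $I=n-2d$, so that $\rho_I\ge\varepsilon^{-1+\delta}$.

Apply Proposition 7, with $A+d$ in place of $A$, at every center in $B(0,\rho_I)$ and for every $\sigma=\rho_{i-1}$ with $2\le i<I$. All these conclusions hold together with probability at least $1-C\varepsilon^A$.

On this event, let $\mathcal S$ be the set of soft sites in $B(0,\rho_I)$. Consider the part of $\mathcal S$ in a ball of radius $\rho_{i+1}$ centered in $B(0,\rho_I)$. A maximal $\rho_i$-separated subset of it has fewer than $2m$ points. This part is therefore covered by $2m$ balls of radius $\rho_i$ centered in $\mathcal S$. Descending from $\rho_I$ to $\rho_2$ gives

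$$
|\mathcal S|\le C(2m)^I\rho_2^d\le C'\varepsilon^{-\delta},
$$

which is the first assertion.

For the second, take $A=d$ and average over translates of the ball. The sites at distance more than $2/\varepsilon$ from the complement of the cube contribute at most $C\varepsilon^{d-(d+1)\delta}$ to $N_L(\varepsilon)$.

The remaining sites form a fraction at most $C/(\varepsilon L)$ of the cube. Given the other site energies, the minimal energies with $s_x=\frac12$ and with $s_x=-\frac12$ differ by $\phi_x$ plus a constant. If $x$ is soft, this difference is at most $\varepsilon$ in absolute value, which has probability at most $\varepsilon/W$. The remaining sites thus contribute at most $C/L$. Replacing $\delta$ by $\delta/(d+1)$ completes the proof. $\square$

## 5. Discussion

We have shown that the ground state of the Efros model has a Coulomb gap with at least the exponent predicted by Efros and Shklovskii. The only randomness used is that of the independent site energies, and the threshold $W_0$ does not depend on $\delta$, $\varepsilon$ or the volume. The first part of Theorem 1 also controls the clustering left open by the stability argument: with overwhelming probability, a ball of radius nearly $1/\varepsilon$ contains fewer soft sites than any fixed power of $1/\varepsilon$.

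The result has two limitations. First, the value of $W_0$ given by the proof is enormous, and the argument does not reach the moderate disorder used in simulations. Strong disorder is needed to freeze sites and to start the iteration. Second, the bound loses a factor $\varepsilon^{-o(1)}$, so it says nothing about the universal prefactors predicted in [7].

Several questions remain. In two dimensions, a matching lower bound would show that the gap has exponent exactly one. In three dimensions, soft dipoles are expected to make the density of states eventually smaller than every power [4, 9]. Proving this would require lower bounds on the number of such excitations, which the isolating lemma does not provide.
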